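# Bounded-rank values of noncommutative polynomials and the Freiheitssatz in every characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a nonconstant noncommutative polynomial over any field. We prove that for every $n$ there are $n\times n$ matrices at which $f$ has rank at most $C$, where $C$ depends only on $\deg f$. The same construction proves the Freiheitssatz for associative algebras and produces algebraically closed skew fields in every characteristic. Both were previously known only in characteristic zero.

## 1. Introduction

Shamovich and Volčič [SV] proved that, over an algebraically closed field of characteristic zero, the function $X\mapsto\operatorname{rk}f(X)$ on matrix tuples determines a noncommutative polynomial $f$ up to stable association. We study how small this function can be, and what it detects about the two-sided ideal $(f)$. For a nonconstant $f\in K\langle x_1,\dots,x_d\rangle$ put
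$$r_f(n)=\min\{\operatorname{rk}f(X):X\in M_n(K)^d\}.$$
Exact matrix zeros need not exist, as $1-[x_1,x_2]$ shows in characteristic zero.

### Previous results

*Low-rank values.* Makar-Limanov conjectured that $\inf_n r_f(n)/n=0$; see [V, Conjecture 6.1]. Rowen and Vishne [RV] obtained triangular values with all but boundedly many diagonal entries prescribed. Yan, Shen and Yang [YSY] recently proved the conjecture for algebraically closed fields of characteristic zero. Their theorem does not bound $r_f(n)$ independently of $n$.

*The Freiheitssatz.* This says that imposing one relation which involves a given generator creates no relation among the other generators. Magnus proved it for groups and Shirshov for Lie algebras. For associative algebras the problem dates from the 1970s [D, C]. Makar-Limanov [ML] solved it in characteristic zero by constructing an algebraically closed skew field; see also [K]. Hedges [H] treated graded algebras. The problem has remained open in positive characteristic [KMRY, §4.3]. There it was not even known whether a nonconstant polynomial always generates a proper ideal [BV, §4].

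### New results

**Theorem A (bounded rank).** *For every $D$ there is a constant $C(D)$ such that, for every field $K$, every nonconstant noncommutative polynomial $f$ over $K$ of degree at most $D$, and every $n$,*
$$r_f(n)\le C(D).$$

Boundedness is new even for a fixed $f$ over $\mathbb C$. The dependence on $D$ is necessary. If $s_{2n}$ is the standard identity of $M_n$, then $f=1+s_{2n}$ has $r_f(n)=n$.

**Theorem B (Freiheitssatz).** *Let $K$ be any field, and let $f\in K\langle y_1,\dots,y_r,z\rangle$ involve $z$.*

1. *The map $K\langle y_1,\dots,y_r\rangle\to K\langle y_1,\dots,y_r,z\rangle/(f)$ is injective.*
2. *For every nonzero $h\in K\langle y_1,\dots,y_r\rangle$ there is a constant $C$ such that, for every $n$, some $X\in M_n(K)^{r+1}$ satisfies*
$$\operatorname{rk}f(X)\le C,\qquad \operatorname{rk}h(X)\ge n-C.$$

Following [ML], a skew field $\mathcal D$ with centre $Z$ is *algebraically closed* if every element of the free product $\mathcal D*_ZZ[z]$ outside $\mathcal D$ has a root in $\mathcal D$.

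**Theorem C.** *Every field is contained in the centre of a noncommutative algebraically closed skew field.*

Our constant $C(D)$ is not explicit, and we do not decide whether $r_f(n)\le1$ for all large $n$.

### Method

We solve $f=0$ exactly in a ring of skew Laurent series in one variable. Its elements are infinite matrices with finitely many nonzero subdiagonals, so passing to a finite block creates an error of bounded rank.

Newton approximation in a noncommutative series ring goes back to [ML]. In [YSY] it is combined with compression of infinite matrices. Both work with differential algebra in characteristic zero. We use three further ingredients:

- a difference ring in which linear recurrences with constant coefficients are solvable in every characteristic;
- *rescaling* homomorphisms, which give the leading equation constant coefficients and shorten the Newton edge when that equation offers no root;
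- a noncommutative form of the Tschirnhaus transformation, which treats multiple roots without dividing by the multiplicity.

The only nonelementary result we quote is Amitsur's theorem on generalized identities, at the end of §6.

## 2. Skew Laurent series and Newton polygons

In §§2–4, $k$ is an algebraically closed field of characteristic $p\ge0$.

### The coefficient ring

Define a commutative polynomial ring $F$ with a $k$-automorphism $\sigma$ as follows.

- If $p=0$, let $F=k[e]$, $\sigma(e)=e+1$ and $e_j=\binom ej$.
- If $p>0$, let $F=k[e_1,e_2,\dots]$, $e_0=1$ and $\sigma(e_j)=e_j+e_{j-1}$.

Put $\Delta=\sigma-1$. In both cases the $e_j$ generate $F$, and $\Delta e_j=e_{j-1}$ for $j\ge1$. A *monomial* of $F$ means a power of $e$ if $p=0$, and a monomial in the $e_j$ if $p>0$.

For $n\in\mathbb Z$, write $a\mapsto a(n)$ for the homomorphism $F\to k$ with $e_j\mapsto\binom nj$. Then $(\sigma a)(n)=a(n+1)$, and $a(0)$ is the constant term of $a$. For a subring $A\subset k$, let $F_A$ be the $A$-subalgebra generated by all the $e_j$. If $a\in F_A$, then $a(n)\in A$ for all $n$.

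**Lemma 1.** *Let $P=(T-1)^mQ$, where $Q\in A[T^{\pm1}]$ and $Q(1)\in A^\times$. Then $P(\sigma)$ maps $F_A$ onto $F_A$, with the same kernel as $\Delta^m$. In particular, $P(\sigma)F=F$ for every nonzero $P\in k[T^{\pm1}]$.*

*Proof.* Give $e_j$ weight $j$. The operator $\Delta$ lowers the weight filtration, so it is locally nilpotent. Hence $\sigma$ and $Q(\sigma)$ are bijective on $F_A$. It remains to show that $\Delta$ is surjective. We have
$$\Delta(e_{j+1}\sigma^{-1}a)=e_ja+e_{j+1}\sigma^{-1}\Delta a .$$
Induction on the least $l$ with $\Delta^la=0$ now gives $e_ja\in\Delta F_A$ for all $j\ge0$ and $a\in F_A$. Take $j=0$. ∎

Let
$$R=F[t^{\pm1};\sigma]\ \subset\ \widehat R=F((t;\sigma)),\qquad ta=\sigma(a)t\quad(a\in F),$$
and let $v$ be the $t$-adic valuation. A series is *tame* if all its coefficients lie in $F_A$ for one finitely generated subring $A\subset k$. The tame series form a ring containing $R$.

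### Newton polygons

Let $R\langle z\rangle=R*_kk[z]$. It has a $k$-basis consisting of the *words*
$$m_0t^{i_0}\,z\,m_1t^{i_1}\,z\cdots z\,m_jt^{i_j},\tag{1}$$
where the $m_l$ are monomials of $F$. The word (1) has *degree* $j$ and *order* $i_0+\dots+i_j$. Both are gradings of $R\langle z\rangle$.

For $u\ne0$, let $v(u)$ be the least order of a word in $u$, and let $\operatorname{in}(u)$ be the part of that order. Put $v(0)=\infty$. Call $u$ *pure* if all the $m_l$ in all its words equal $1$.

Write $f_j$ for the degree $j$ part of $f$. Suppose $f$ is nonconstant, meaning $f\notin R$, and $f_0\neq0$. Define its *slope*, *edge*, *multiplicity* and *edge polynomial* by
$$g(f)=\max_{j\ge1}\frac{v(f_0)-v(f_j)}j,\qquad E(f)=\{j\ge0:\ v(f_j)+jg(f)=v(f_0)\},$$
$$\mu(f)=\max E(f)\ge1,\qquad \operatorname{In}f=\sum_{j\in E(f)}\operatorname{in}(f_j).$$
If $f$ is nonconstant and $f_0=0$, put $g(f)=\infty$ and $\mu(f)=0$.

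**Lemma 2.** *Suppose $\mu=\mu(f)\ge1$, $g=g(f)\in\mathbb Z$ and $a\in Ft^g$. Put $f'=f(z+a)$ and $H=(\operatorname{In}f)(z+a)$. Then $\operatorname{in}(f'_\mu)=\operatorname{in}(f_\mu)$. Moreover:*

1. *If $H_0\ne0$, then $g(f')=g$, $\mu(f')=\mu$ and $\operatorname{In}f'=H$.*
2. *If $H_0=0$, then $g(f')>g$ and $\mu(f')\le\min\{j:H_j\ne0\}\le\mu$.*

*Proof.* Give a word the weight (order) $+\,g\cdot$(degree). The part of $f$ of least weight is $\operatorname{In}f$, and its weight is $v(f_0)$. The substitution $z\mapsto z+a$ preserves weights. Hence
$$v(f'_j)+jg\ge v(f_0),$$
with equality exactly when $H_j\ne0$, in which case $\operatorname{in}(f'_j)=H_j$. Since $H$ has degree $\mu$ and $H_\mu=\operatorname{in}(f_\mu)$, the first assertion and part 1 follow.

In part 2 we may assume $f'_0\ne0$. Let $j$ be least with $H_j\ne0$. Then $v(f'_0)>v(f'_j)+jg$, so $g'=g(f')>g$. For $i>j$ it follows that
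$$v(f'_i)+ig'>v(f'_j)+jg'\ge v(f'_0).$$
Thus $i\notin E(f')$. ∎

## 3. Rescalings

Some equations have no solution in $\widehat R$. An example is $e_1z-ze_1=1$, since the left side always has zero coefficient at $t^0$. We therefore allow the coefficients to be moved by a homomorphism.

A *rescaling of index* $L\ge1$ is a $k$-algebra homomorphism $\varphi:R'\to R$ with $\varphi(t)=t^L$, where $R'\subset R$ is a subalgebra containing $t^{\pm1}$. If $f\in R'\langle z\rangle$, we say that $\varphi$ is *defined on* $f$, and write $\varphi f$ for the result of applying it to the coefficients. For a finite set $U\subset R$ and $\varepsilon>0$, we call $\varphi$ *$(U,\varepsilon)$-close* if $U\subset R'$ and
$$|v(\varphi u)/L-v(u)|<\varepsilon\qquad\text{for all nonzero }u\in U.$$

**Lemma 3.** *Let $\mathcal M$ be a finite set of monomials of $F$ containing $1$, and let $N\ge1$. There is an injective map $w:\mathcal M\to N\mathbb Z_{\ge0}$ with $w(1)=0$ and the following property. For infinitely many multiples $L$ of $N$, there is a rescaling $\varphi_L$ of index $L$, whose domain contains $\mathcal M$, such that*
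$$\varphi_L(m)=t^{-w(m)}+(\text{terms of higher order})\qquad(m\in\mathcal M).$$

*Proof.* If $p=0$, put $\varphi_L(t)=t^L$ and $\varphi_L(e)=e/L+t^{-N}$. This respects the relation $tet^{-1}=e+1$, and we can take $w(e^i)=Ni$.

Let $p>0$. Suppose $\mathcal M\subset k[e_1,\dots,e_n]$, and let $R'=k[e_1,\dots,e_n][t^{\pm1};\sigma]$. Let $q_0$ be the largest power of $p$ dividing $N$. Fix a power $q$ of $p$ with $q>q_0n$, and an integer $c\ge2$ larger than every exponent in every monomial of $\mathcal M$. Put $w_0=0$ and $w_j=qNc^j$ for $1\le j\le n$.

Take any $L=NL'$ with $p\nmid L'$. Then $T^L-1=(T-1)^{q_0}Q(T)$ with $Q(1)\ne0$. Writing $V_i=\operatorname{span}(e_0,\dots,e_i)$, we see that $\sigma^L-1$ maps $V_{i+q_0}$ onto $V_i$. So there are $e'_j\in V_{q_0j}$ with
$$e'_0=1,\qquad(\sigma^L-1)e'_j=e'_{j-1}\quad(1\le j\le n).$$
The operator $\sigma^q-1=\Delta^q$ kills $V_{q_0n}$. Hence $t^q$ commutes with all these $e'_j$, and the elements
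$$\tilde e_j=\sum_{i=0}^je'_{j-i}\,t^{-w_i}\qquad(0\le j\le n)$$
commute with each other. They satisfy $\tilde e_0=1$ and $t^L\tilde e_jt^{-L}=\tilde e_j+\tilde e_{j-1}$.

Thus $t\mapsto t^L$, $e_j\mapsto\tilde e_j$ defines a rescaling on $R'$. The term of least order in $\tilde e_j$ is $t^{-w_j}$. So we can take $w(\prod e_j^{a_j})=\sum a_jw_j$, which is injective on $\mathcal M$ by the choice of $c$. ∎

The map $w$ does not depend on $L$. Below, $L$ ranges over the indices supplied by Lemma 3, and $O(1)$ means bounded independently of $L$.

**Lemma 4.** *Let $u,f\in R\langle z\rangle$ involve only monomials from $\mathcal M$. The following hold for all large $L$.*

1. *Suppose $u\ne0$ is homogeneous of degree $j\ge0$. Let $W$ be the maximum of $w(m_0)+\dots+w(m_j)$ over the words (1) in $\operatorname{in}(u)$. Then*
$$v(\varphi_Lu)=Lv(u)-W.$$
*One obtains $\operatorname{in}(\varphi_Lu)$ from $\operatorname{in}(u)$ by keeping the words that attain $W$ and replacing each factor $mt^i$ by $t^{Li-w(m)}$. In particular $\operatorname{in}(\varphi_Lu)$ is pure, and it equals $\varphi_L(\operatorname{in}u)$ if $\operatorname{in}(u)$ is pure.*
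2. *Suppose $f$ is nonconstant, $f_0\ne0$ and $N=(\deg f)!$. Then $f'=\varphi_Lf$ has integer slope and pure edge polynomial, and*
$$g(f')=Lg(f)+O(1),\qquad E(f')\subset E(f).$$

*Proof.* For $L>\max w$, the map $(m,i)\mapsto Li-w(m)$ is injective on $\mathcal M\times\mathbb Z$. So the stated replacement takes distinct words to distinct words. The image of a word under $\varphi_L$ is its replacement plus terms of higher order. The replacement of (1) has order $L\sum i_l-\sum w(m_l)$. For large $L$, this is least exactly for the words described in part 1, and their replacements cannot cancel.

For part 2, apply part 1 to each nonzero $f_j$. All the numbers $v(f'_j)$ are divisible by $N$, and
$$\frac{v(f'_0)-v(f'_j)}j=L\,\frac{v(f_0)-v(f_j)}j+O(1)\qquad(j\ge1).$$
The assertions follow. ∎

A *standard family for $(f,U)$* is a family $\varphi_L$ from Lemma 3, with $N=(\deg f)!$ and with $\mathcal M$ containing all monomials that occur in $f$ or in $U$. By Lemma 4(1) with $j=0$, it is $(U,\varepsilon)$-close for large $L$.

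## 4. Existence of roots

**Theorem D.** *Let $f\in R\langle z\rangle$ be nonconstant. Let $\gamma<g(f)$ be real, let $U\subset R$ be finite, and let $\varepsilon>0$. There are a $(U,\varepsilon)$-close rescaling $\varphi$ defined on $f$, of some index $L$, and a tame $x\in\widehat R$ such that*
$$(\varphi f)(x)=0,\qquad v(x)>L\gamma .$$

Call a nonconstant $f$ *bad* if the conclusion fails for some such triple $(\gamma,U,\varepsilon)$, called a *witness*. A bad $f$ has $f_0\neq0$, since otherwise $\varphi=\mathrm{id}$ and $x=0$ would do.

**Lemma 5.** *Let $f$ be bad with witness $(\gamma,U,\varepsilon)$. Let $\varphi$ be a $(U,\varepsilon)$-close rescaling of index $L$ defined on $f$, and let $a\in R$ satisfy $v(a)>L\gamma$. If $f'=(\varphi f)(z+a)$ is nonconstant and $g(f')>L\gamma$, then $f'$ is bad.*

*Proof.* Write $f$ using a finite set $U_0$ of coefficients from the domain of $\varphi$. Put $U'=\varphi(U\cup U_0)\cup\{a\}$. If $f'$ is not bad, the conclusion of Theorem D for $(f',L\gamma,U',\varepsilon')$ gives a rescaling $\varphi'$ of index $L'$ and a tame root $x'$.

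The composite $\varphi'\varphi$, taken on the preimage of the domain of $\varphi'$, is a rescaling of index $LL'$ defined on $f$. The series $x=x'+\varphi'(a)$ is a tame root of $\varphi'\varphi f$. For small $\varepsilon'$, the composite is $(U,\varepsilon)$-close and $v(x)>LL'\gamma$. This contradicts the choice of the witness. ∎

Together with Lemmas 2 and 4, this gives two rules.

- **(B1)** If $f$ is bad with integer slope $g$, and $a\in Ft^g$, then $f(z+a)$ is bad.
- **(B2)** If $f$ is bad with witness $(\gamma,U,\varepsilon)$, and $\varphi_L$ is a standard family for $(f,U)$, then $\varphi_Lf$ is bad for large $L$.

Neither operation increases the multiplicity.

Assume, for a contradiction, that bad polynomials exist. **Let $\mu\ge1$ be the least multiplicity of a bad polynomial.**

**Lemma 6.** *Let $f$ be bad, with multiplicity $\mu$, integer slope $g$ and pure edge polynomial. Put $\tau=\operatorname{in}(f_\mu)$. Then $\operatorname{In}f=\tau(z-a)$ for some $a\in Ft^g$.*

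*Proof.* For any integer $c$ we may replace $f(z)$ by $f(t^czt^{g-c})\,t^{-v(f_0)}$. This preserves badness, because rescalings send powers of $t$ to powers of $t$. It also preserves the other hypotheses and the conclusion. So assume $g=v(f_0)=0$.

A pure word of order zero is a product of conjugates $t^izt^{-i}$. By taking $c$ large, we may assume that only $i\ge0$ occur in $\operatorname{In}f$. Put $\delta_L(y)=t^Lyt^{-L}-y$. Since $t^izt^{-i}=(1+\delta_1)^iz$, we can write
$$\operatorname{In}f=G(\delta_1^rz,\ \delta_1^{r+1}z,\ \dots).$$
Here $G\in k\langle Z_r,Z_{r+1},\dots\rangle$ has degree $\mu$ and nonzero constant term, and $r\ge0$ is chosen so that $Z_r$ occurs in $G$.

*Case 1: $G(T,0,0,\dots)\in k[T]$ is nonconstant.* Let $\alpha$ be a root, and put $a=\alpha e_r$. Then $\delta_1^ra=\alpha$ and $\delta_1^ia=0$ for $i>r$. So $H=(\operatorname{In}f)(z+a)$ has $H_0=0$. By (B1), $f(z+a)$ is bad. By Lemma 2(2) and the minimality of $\mu$, we get $H_j=0$ for all $j<\mu$. Thus $H=\tau$, as required.

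*Case 2: $G(T,0,0,\dots)$ is constant.* We show that this is impossible. Let $(\gamma,U,\varepsilon)$ be a witness, so $\gamma<0$, and let $\varphi_L$ be a standard family for $(f,U)$. By Lemma 1, choose $b\in F$, depending on $L$, with $(\sigma^L-1)^rb=1$. Put $a=bt^{-1}$. Then
$$v(a)=-1,\qquad\delta_L^ra=t^{-1},\qquad\delta_L^ia=0\quad(i>r).$$
Every word of $f-\operatorname{In}f$ has order at least $1$. Therefore $f'=(\varphi_Lf)(z+a)$ satisfies
$$f'=G(\delta_L^rz+t^{-1},\ \delta_L^{r+1}z,\ \dots)+\big(\text{terms of order at least }L-O(1)\big).\tag{2}$$

In the free algebra $k\langle T,Z_r,Z_{r+1},\dots\rangle$ consider
$$G^*=G(Z_r+T,Z_{r+1},\dots)-G(Z_r,Z_{r+1},\dots).$$
Setting $Z_r=0$ shows that $G^*\ne0$, because $Z_r$ occurs in $G$. Every monomial of $G^*$ contains $T$, so it has fewer than $\mu$ letters $Z_i$. By the hypothesis of Case 2, it has at least one letter $Z_i$.

For $L>\mu$, the substitution $T\mapsto t^{-1}$, $Z_i\mapsto\delta_L^iz$ $(i\ge0)$ is injective on polynomials of degree at most $\mu$. Indeed, after an invertible triangular change of the $Z_i$, we may use $Z_i\mapsto t^{Li}zt^{-Li}$ instead. Then $T^{n_0}Z_{i_1}T^{n_1}\cdots Z_{i_j}T^{n_j}$ goes to the pure word with exponents
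$$Li_1-n_0,\quad L(i_2-i_1)-n_1,\quad\dots,\quad-Li_j-n_j .$$
Reduction modulo $L$ recovers the $n_l$, and then the $i_l$ are determined.

Under this substitution, monomials containing $T$ acquire negative order, and the others acquire order zero. So for large $L$, equation (2) gives
$$v(f'_0)=0,\qquad v(f'_j)\ge0\ \text{ for all }j\ge\mu,\qquad v(f'_j)<0\ \text{ for some }0<j<\mu .$$
Hence $g(f')>0$ and $\mu(f')<\mu$. Also $v(a)>L\gamma$ for large $L$, so $f'$ is bad by Lemma 5. This contradicts the minimality of $\mu$. ∎

### Proof of Theorem D

By (B2) and Lemma 4, there is a bad $f$ of multiplicity $\mu$ for which $\tau=\operatorname{in}(f_\mu)$ is pure. For such an $f$ define the finite set
$$S(\tau)=\{n-n'-n'':\ n,n',n''\text{ are exponents of }t\text{ in words of }\tau\},$$
where zero exponents are included, and put
$$\beta(f)=\#\{s\in S(\tau):s\ge g(f)\}.$$
Choose such an $f$ with $\beta(f)$ minimal. We will translate $f$ so that, after rescaling, its edge polynomial cannot have the form $\tau'(z-a)$ required by Lemma 6.

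**Step 1: extracting a coefficient in degree $\mu-1$.** Write
$$\tau=\sum_{\zeta=(\zeta_2,\dots,\zeta_\mu)}\tau_\zeta(z)\,zt^{\zeta_2}\cdots zt^{\zeta_\mu},$$
where each $\tau_\zeta$ is pure of degree one. For $\mu=1$ the tuple $\zeta$ is empty. The element $\tau_\zeta$ is homogeneous of order $c_\zeta=v(\tau)-\sum\zeta_l$. Hence there is $P_\zeta\in k[T^{\pm1}]$, nonzero when $\tau_\zeta\ne0$, such that
$$\tau_\zeta(bt^g)=P_\zeta(\sigma)(b)\,t^{g+c_\zeta}\qquad(b\in F,\ g\in\mathbb Z).\tag{3}$$
Choose $\eta$ so that $P_\eta\ne0$ has the least order of vanishing at $T=1$. By Lemma 1, $\ker P_\eta(\sigma)\subset\ker P_\zeta(\sigma)$ for all $\zeta$. Therefore
$$\tau(a)\ne0\ \Longrightarrow\ \tau_\eta(a)\ne0\qquad(a\in Ft^g).\tag{4}$$

For $u=\sum b_lt^l\in R$, put $\pi_i(u)=b_i(0)$. Define a linear map $\kappa$ from the degree $\mu-1$ part of $R\langle z\rangle$ to $R$ by
$$\kappa(u_1zu_2\cdots zu_\mu)=u_1\,\pi_{\eta_2}(u_2)\cdots\pi_{\eta_\mu}(u_\mu).$$
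Thus $\kappa$ sends the word $mt^izt^{\eta_2}\cdots zt^{\eta_\mu}$ to $mt^i$, and kills all words not of this form.

For $a\in Ft^g$ we claim that
$$\kappa\big(\tau(z+a)_{\mu-1}\big)=\tau_\eta(a)+\rho,\qquad\text{where }\rho\in k[t^{\pm1}],\text{ and }\rho=0\text{ if }g\notin S(\tau).\tag{5}$$
To see this, replace one $z$ by $a$ in each word $t^{n_0}zt^{n_1}\cdots zt^{n_\mu}$ of $\tau$. Replacing the first $z$ contributes $\tau_\eta(a)$ in total. Replacing the $l$-th $z$, with $l\ge2$, contributes a scalar multiple of $t^{n_0}$. That scalar vanishes unless $n_{l-1}+g+n_l=\eta_l$, which forces $g\in S(\tau)$.

**Step 2: the Tschirnhaus transformation.** Put $\lambda(f)=\kappa\big((\operatorname{In}f)_{\mu-1}\big)$. We show that, after translations as in (B1), we may assume
$$\lambda(f)=0,\qquad\text{or else}\qquad g(f)\in S(\tau)\ \text{ and }\ \lambda(f)\in k[t^{\pm1}].\tag{6}$$
These translations preserve badness, $\mu$ and $\tau$. They do not decrease the slope, so $\beta$ remains minimal.

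Let $g=g(f)$. If $g\notin\mathbb Z$, then $\mu-1\notin E(f)$, so $\lambda(f)=0$.

If $g\in\mathbb Z$, then $\lambda(f)\in Ft^{g+c_\eta}$. By (3) and Lemma 1, there is $a\in Ft^g$ with $\tau_\eta(a)=-\lambda(f)$. For $H=(\operatorname{In}f)(z+a)$, equation (5) gives $\kappa(H_{\mu-1})=\rho$. If $H_0\ne0$, then $f(z+a)$ satisfies (6) by Lemma 2(1). If $H_0=0$, the slope strictly increases, and we repeat the procedure with $f(z+a)$.

Suppose the procedure never stops. It produces elements $a_i\in Ft^{g_i}$, for integers $g(f)=g_0<g_1<\cdots$, with
$$v\big(f(a_0+\dots+a_{i-1})\big)=v(\tau)+\mu g_i\longrightarrow\infty .$$
So $x=\sum a_i\in\widehat R$ is a root of $f$, and $v(x)\ge g(f)$.

The choices can be made so that $x$ is tame. Before starting, fix a finitely generated subring $A\subset k$ such that $P_\eta$ satisfies the hypothesis of Lemma 1 over $A$, and such that $f$ lies in the ring generated by $F_A$, $t^{\pm1}$ and $z$. This ring is graded by order and by degree, and $\kappa$ maps its degree $\mu-1$ part into $F_A[t^{\pm1};\sigma]$. By Lemma 1, we can therefore choose $a_i\in F_At^{g_i}$ at every step.

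Then $\varphi=\mathrm{id}$ and $x$ show that $f$ is not bad, a contradiction. So the procedure stops, and we may assume (6).

**Step 3: the contradiction.** Take a standard family as in (B2) and a large $L$. Put $f'=\varphi_Lf$, $g=g(f)$ and $g'=g(f')$. Then $f'$ is bad, with multiplicity $\mu$, integer slope and pure edge polynomial. By Lemma 4,
$$\tau':=\operatorname{in}(f'_\mu)=\varphi_L\tau,\qquad S(\tau')=L\cdot S(\tau),\qquad g'=Lg+O(1).$$
For large $L$, every $s\in S(\tau)$ with $s<g$ has $Ls<g'$. Hence $\beta(f')\le\beta(f)$.

By Lemma 6, $\operatorname{In}f'=\tau'(z-a)$ for some $a\in Ft^{g'}$. By (B1) and Lemma 2, the polynomial $f'(z+a)$ is bad of multiplicity $\mu$. Its degree $\mu$ part has initial form $\tau'$, and its slope exceeds $g'$. If $g'$ belonged to $S(\tau')$, this polynomial would have smaller $\beta$ than $f$. Hence
$$g'\notin S(\tau').\tag{7}$$

Apply Step 1 to $\tau'$. Its Laurent polynomials are $P_\zeta(T^L)$, indexed by $L\zeta$. The substitution $T\mapsto T^L$ multiplies all orders of vanishing at $1$ by the same factor. So we may choose $\eta'=L\eta$, with corresponding map $\kappa'$. Since $\tau'(-a)=\operatorname{in}(f'_0)\ne0$, statements (4), (5) and (7) give
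$$\kappa'\big((\operatorname{In}f')_{\mu-1}\big)=\tau'_{\eta'}(-a)\ne0 .$$
Thus $\mu-1\in E(f')\subset E(f)$, and $\operatorname{in}(f'_{\mu-1})$ contains a word
$$t^{i'}zt^{L\eta_2}\cdots zt^{L\eta_\mu}.$$

By Lemma 4(1) and the injectivity of $(m,i)\mapsto Li-w(m)$, this word is the replacement of a word $mt^izt^{\eta_2}\cdots zt^{\eta_\mu}$ of $\operatorname{in}(f_{\mu-1})$. So $mt^i$ occurs in $\lambda(f)$. Now (6) forces $g\in S(\tau)$ and $m=1$. The order of the replacement is then $L$ times the order of the original word, so $v(f'_{\mu-1})=Lv(f_{\mu-1})$. Also $v(f'_\mu)=Lv(f_\mu)$. Therefore
$$g'=v(f'_{\mu-1})-v(f'_\mu)=Lg\in S(\tau').$$
This contradicts (7), and Theorem D is proved. ∎

## 5. Matrices

### Proof of Theorem B

Let $k$ be an algebraic closure of $K$. Fix a nonzero $h\in K\langle y_1,\dots,y_r\rangle$, and let $D\ge\deg f,\deg h$. By adding an unused variable we may assume $r\ge1$.

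**Substituting for the $y_i$.** Choose a finite string $\ell_0\ell_1\cdots\ell_M$ in the letters $1,\dots,r$ which contains every string of length at most $D$ as a consecutive substring. The matrix $\big(\binom nj\big)_{0\le n,j\le M}$ is unitriangular. So there are $a_i\in F$ such that, for $0\le n\le M$, the value $a_i(n)$ is $1$ if $\ell_n=i$ and $0$ otherwise.

Put $Y_i=a_it$. Then
$$Y_{i_1}\cdots Y_{i_l}=a_{i_1}\sigma(a_{i_2})\cdots\sigma^{l-1}(a_{i_l})\,t^l .$$
For $0\le n\le M-l+1$, this coefficient takes the value $1$ at $n$ if the string $i_1\cdots i_l$ starts at position $n$, and $0$ otherwise. Hence the products of at most $D$ of the $Y_i$ are linearly independent over $k$. It follows that $h(Y)\ne0$ and that $f(Y,z)\in R\langle z\rangle$ is nonconstant.

Apply a rescaling from Lemma 3 to the $Y_i$, with $\mathcal M$ containing all monomials in the $Y_i$, in $h(Y)$ and in $f(Y,z)$. By Lemma 4(1), we may then also assume that $\operatorname{in}h(Y)=\alpha t^s$ for some $\alpha\in k^\times$ and $s\in\mathbb Z$.

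**Solving for $z$.** Apply Theorem D to $f(Y,z)$, with $U=\{Y_1,\dots,Y_r,\ h(Y)-\alpha t^s\}$ and $\varepsilon=1$. We obtain a tuple $\xi=(\varphi Y_1,\dots,\varphi Y_r,x)$ of tame series with
$$f(\xi)=0,\qquad h(\xi)=\alpha t^{Ls}+(\text{terms of higher order}).\tag{8}$$
In particular $h\notin(f)$. This proves part 1.

**Passing to finite matrices.** To $u=\sum u_lt^l\in\widehat R$ attach the $\mathbb Z\times\mathbb Z$ matrix $[u]$ with entries
$$[u]_{i,j}=u_{j-i}(i).$$
These entries vanish for $j<i+v(u)$, so products of such matrices involve only finite sums. The identity $(\sigma a)(i)=a(i+1)$ shows that $u\mapsto[u]$ is an algebra homomorphism. Let $[u]_n$ be the block with row and column indices $1,\dots,n$.

Choose $b\ge0$ so that all components of $\xi$ have valuation at least $-b$, and put $X=[\xi]_n$. The $(i,j)$ entry of a product of at most $D$ components of $[\xi]$ is a sum over paths from $i$ to $j$. Each step of such a path decreases the index by at most $b$. So the path stays in the interval $[i-Db,\ j+Db]$. If $i>Db$ and $j\le n-Db$, it stays in $[1,n]$.

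Consequently, for every polynomial $P$ of degree at most $D$, the matrix $P(X)-[P(\xi)]_n$ is supported on the first $Db$ rows and the last $Db$ columns. Its rank is therefore at most $2Db$.

By (8), $[f(\xi)]_n=0$. For $n>|Ls|$, the matrix $[h(\xi)]_n$ contains a triangular submatrix of size $n-|Ls|$ with all diagonal entries $\alpha$. Thus, with $C_0=2Db+|Ls|$,
$$\operatorname{rk}f(X)\le C_0,\qquad\operatorname{rk}h(X)\ge n-C_0\qquad\text{for all }n.$$

**Descending to $K$.** By tameness, the entries of all these tuples $X$ lie in one finitely generated subring of $k$. Hence they lie in one finite extension $K'/K$, of degree $\nu$ say. The regular representation $K'\to M_\nu(K)$ multiplies sizes and ranks by $\nu$. Padding the tuples with a zero block of size less than $\nu$ gives every size. This proves part 2 with $C=\nu(C_0+1)$. ∎

The last paragraph also shows:

> (∗) The entries of the tuples in Theorem B(2), for all $n$ together, can be taken in a single finitely generated subring of $K$.

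### Proof of Theorem A

Choose a nonconstant monomial of $f$ and set all variables not in it equal to zero. This reduces the theorem to polynomials in $D$ variables.

Suppose it fails for some $D$. Then there are fields $K_i$, nonconstant polynomials $f^{(i)}\in K_i\langle x_1,\dots,x_D\rangle$ of degree at most $D$, and integers $n_i$, with $r_{f^{(i)}}(n_i)>i$. Let $K$ be a nonprincipal ultraproduct of the $K_i$, and let $f$ be the nonconstant polynomial over $K$ defined by the $f^{(i)}$.

Apply Theorem B(2) with $h=1$, together with (∗). We obtain a constant $C$ and a finitely generated subring $A\subset K$, containing the coefficients of $f$, with the following property. For every $n$ there is $X\in M_n(A)^D$ such that all minors of $f(X)$ of size $C+1$ vanish.

The ring $A$ is finitely presented over $\mathbb Z$. So for almost all $i$ there is a ring homomorphism $A\to K_i$ taking $f$ to $f^{(i)}$. It preserves the vanishing of minors. Hence, for almost all $i$, we have $r_{f^{(i)}}(n)\le C$ for every $n$. This is a contradiction. ∎

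## 6. Algebraically closed skew fields

Let $k$ be the algebraic closure of a prime field, and fix a nonprincipal ultrafilter $\omega$ on $\mathbb N$. For a sequence $\mathbf L=(L_i)$ of positive integers, let $\mathcal O(\mathbf L)$ be the $k$-algebra of sequences $(a_i)$ in $R$ with
$$\lim_\omega v(a_i)/L_i>-\infty .$$
The sequences for which this limit is $+\infty$ form a proper ideal. Let $\mathcal R(\mathbf L)$ be the quotient.

A *polynomial expression* over a ring $B$ is a finite sum of terms $c_0zc_1\cdots zc_j$ with $c_l\in B$.

**Lemma 7.** *Let $B\subset\mathcal R(\mathbf L)$ be a countable $k$-subalgebra. Let $f$ be a polynomial expression over $B$ that is not constant as a function on $B$. Then there is a $k$-algebra embedding $\psi:B\to\mathcal R(\mathbf L'')$, for some $\mathbf L''$, such that $\psi f$ has a root.*

*Proof.* Choose a countable subalgebra $\widetilde B=\{b^{(1)},b^{(2)},\dots\}$ of $\mathcal O(\mathbf L)$ mapping onto $B$. Lifting the coefficients of $f$ to $\widetilde B$ gives elements $f^{(i)}\in R\langle z\rangle$.

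For $b\in R$ we have $v(f^{(i)}_j(b))\ge v(f^{(i)}_j)+jv(b)$. Since $f$ is not a constant function, it follows that $\lim_\omega v(f^{(i)}_j)/L_i<\infty$ for some $j\ge1$. Also $\lim_\omega v(f_0^{(i)})/L_i>-\infty$. So there is a real $c$ such that, for almost all $i$, the polynomial $f^{(i)}$ is nonconstant and $g(f^{(i)})>-cL_i$.

For these $i$, apply Theorem D with $\gamma=-cL_i$, $U=\{b^{(1)}_i,\dots,b^{(i)}_i\}$ and $\varepsilon=1$. We obtain rescalings $\varphi_i$ of indices $L'_i$, and roots in $\widehat R$. Put $L''_i=L_iL'_i$, and put $L''_i=1$ for the remaining $i$. Truncating the roots sufficiently far out gives $x_i\in R$ with
$$v(x_i)>-cL''_i,\qquad v\big((\varphi_if^{(i)})(x_i)\big)\ge iL''_i .$$

Let $(b_i)\in\widetilde B$. For almost all $i$, the element $\varphi_i(b_i)$ is defined, and either $b_i=0$ or
$$\big|v(\varphi_ib_i)/L''_i-v(b_i)/L_i\big|<1.$$
So $(b_i)\mapsto(\varphi_ib_i)$ defines a homomorphism $\widetilde B\to\mathcal R(\mathbf L'')$ with the same kernel as $\widetilde B\to B$. It induces the embedding $\psi$, and the class of $(x_i)$ is a root of $\psi f$. ∎

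### Proof of Theorem C

Let $B_0=R$, embedded as constant sequences in $\mathcal R(1,1,\dots)$. It is countable and noncommutative. Using Lemma 7 repeatedly, adjoin one root at a time to build a chain of countable $k$-algebras $B_0\subset B_1\subset\cdots$, each embeddable in some $\mathcal R(\mathbf L)$. Each $B_n$ has only countably many polynomial expressions. By a diagonal enumeration, we can arrange that the union has the following property:

> (†) Every polynomial expression that defines a nonconstant function has a root.

Property (†) is a scheme of first-order sentences, so it passes to ultrapowers. The centre of an ultrapower contains the corresponding ultrapower of $k$. That is an algebraically closed field, and its cardinality can be made arbitrarily large. Hence any given field of the same characteristic as $k$ lies in the centre of a noncommutative ring $\mathcal D$ satisfying (†).

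Applying (†) to $az-1$ shows that every nonzero $a\in\mathcal D$ has a right inverse. So $\mathcal D$ is a skew field. Let $Z$ be its centre. For $a\notin Z$, the $Z$-linear map $z\mapsto az-za$ is surjective by (†), and it is not injective. Thus $\dim_Z\mathcal D=\infty$.

Amitsur's theorem [A] states that if a skew field $\mathcal D$ is infinite-dimensional over its centre $Z$, then no nonzero element of $\mathcal D*_ZZ[z]$ vanishes identically on $\mathcal D$. Let $f\in\mathcal D*_ZZ[z]$ lie outside $\mathcal D$. Applying the theorem to $f-f(0)$ shows that $f$ defines a nonconstant function. By (†), it has a root. ∎
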